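\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Rk}{\medskip\noindent{\em Remark.} }
\newcommand{\Def}{\medskip\noindent{\em Definition.} }
\newcommand{\lp}{\langle}
\newcommand{\rp}{\rangle}
\newcommand{\pt}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\Di}{\mathcal D}
\newcommand{\hD}{\hat{\mathcal D}}
\newcommand{\hn}{\hat\nabla}
\newcommand{\bn}{\bar\nabla}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{\sc The Horowitz--Myers Inequality with a Calabi--Yau Factor at Infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the AdS soliton has the least mass among spin manifolds of dimension $n\geq5$ with scalar curvature at least $-n(n-1)$ whose conformal infinity is a circle times a manifold $X$ with a parallel spinor. For instance, $X$ may be a K3 surface or a simply connected Calabi--Yau, $G_2$ or $Spin(7)$ manifold.
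\end{abstract}

With a negative cosmological constant, the dominant energy condition on a maximal slice $(M^n,g)$ gives the scalar curvature bound $R\geq-n(n-1)$. We consider complete connected manifolds without boundary which, outside a compact set, are diffeomorphic to $[r_0,\infty)\times S^1\times X$, with
\begin{equation}\label{asy}
g=r^{-2}dr^2+r^2\gamma+r^{2-n}Q+o(r^{-n}),\qquad \gamma=d\theta^2+g_X .
\end{equation}
Here $\theta\in\mathbb R/L\mathbb Z$, $(X,g_X)$ is closed, connected and Ricci flat, and $Q$ is a smooth symmetric $2$-tensor on $S^1\times X$. The remainder and its first two derivatives are $o(r^{-n})$ with respect to $r^{-2}dr^2+r^2\gamma$. Up to normalization, the mass \cite{W}, \cite{CH} is
\[ m(g)=\frac{n}{L\vol(X)}\int_{S^1\times X}\tr_\gamma Q . \]

This mass can be negative. The AdS soliton is a metric on $\mathbb R^2\times X$ with $R=-n(n-1)$ and $m=-(4\pi/nL)^n$. When $X$ is a torus, Horowitz and Myers \cite{HM} conjectured that the soliton on the shortest circle is the state of least energy. After partial results, including \cite{GSW}, \cite{B}, \cite{LZ}, the following was proved in \cite{BH1}.

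\begin{theo}[Brendle--Hung]
Let $3\leq n\leq7$ and let $X$ be a flat torus. Suppose that $M$ is orientable and that the projection of the end to $X$ extends to $M$. If $R\geq-n(n-1)$, then $m(g)\geq-(4\pi/nL)^n$.
\end{theo}

They also treat flat metrics $\gamma$ which are not products and, in \cite{BH2}, the case of equality.

The soliton exists for every Ricci flat $X$, and so does the question whether it minimizes mass. Neither standard method answers it when $X$ is a simply connected Calabi--Yau manifold. The slicing by minimal hypersurfaces in \cite{BH1} needs $n-2$ classes in $H^1(X)$. Witten's argument \cite{Wi} needs a parallel spinor on $S^1\times X$, and there is none when the circle bounds a disk. Our main result is

\begin{theo}\label{main}
Let $(M^n,g)$, $n\geq5$, be a spin manifold as in \eqref{asy}. Suppose that $X$, with the spin structure induced from $M$, has a nonzero parallel spinor. If $R\geq-n(n-1)$, then
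\[ m(g)\geq-\Big(\frac{4\pi}{nL}\Big)^n . \]
For every such $X$ and every $L$, the AdS soliton attains this bound.
\end{theo}

\Rk No symmetry, no upper bound on the dimension and no further condition on the topology of $M$ is assumed. The spin structure along the circle is arbitrary, but the condition along $X$ cannot be dropped (Section 7). We do not prove that the soliton is the only case of equality.

\medskip
The proof cuts $M$ into thin wedges along capillary hypersurfaces, which removes the circle. We then apply Witten's argument to one wedge, with a potential that depends on the distance to the boundary and is read off from the soliton.

Several tools come from earlier work. Cutting along minimal hypersurfaces and smoothing the singular pieces through their equidistants are ideas of Gromov \cite{G1}, \cite{G2}. Our boundary condition for spinors is of the type used for polytopes by Brendle \cite{Br} and by Chai and Wan \cite{CW}; see also \cite{Bi} for the rounding of corners. Parallel spinors on a compact factor serve as data at infinity as in \cite{CH}, \cite{D}. Lemma \ref{normal} is a variant of deformations in \cite{ACG}, \cite{CGNP}.

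Throughout, the mean curvature $H$ is the divergence of the unit normal, which for a domain is the outer normal. Inner products of spinors are real parts, and $\Lip\alpha$ denotes the local Lipschitz constant, an upper semicontinuous function. We use the basic theory of perimeter minimizing sets as in \cite{Ma}.

\section{Parallel spinors and the soliton}

By \cite{Wa}, a closed simply connected manifold with holonomy $SU(m)$, $Sp(m)$, $G_2$ or $Spin(7)$ has a nonzero parallel spinor. Its spin structure is unique. For such $X$, and for their products, Theorem \ref{main} therefore applies to every spin manifold $M$.

We tensor the spinor bundle with $\mathbb C^2$ and fix skew-Hermitian matrices $\tau_1,\tau_2$ on $\mathbb C^2$ with $\tau_1^2=\tau_2^2=-1$ and $\tau_1\tau_2=-\tau_2\tau_1$. They commute with Clifford multiplication, so $v\cdot\tau_i$ is a Hermitian involution for any unit vector $v$. Let $e_r,e_\theta$ be the unit vectors along $\pt_r,\pt_\theta$.

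\begin{lem}\label{killing}
On $[r_0,\infty)\times\mathbb R\times X$ with the metric $U(r)^{-1}dr^2+r^2\gamma$, there is a spinor $\psi_0$ with
\[ |\psi_0|^2=r,\qquad e_r\cdot\tau_1\psi_0=e_\theta\cdot\tau_2\psi_0=\psi_0,\qquad \nabla_v\psi_0=\frac{\sqrt U}{2r}\,v\cdot\tau_1\psi_0 . \]
\end{lem}

\begin{proof}
The metric is $r^2$ times a product metric, which has parallel spinors. The involutions $e_r\cdot\tau_1$ and $e_\theta\cdot\tau_2$ act on these and commute, and $\tau_1,\tau_2$ permute their four joint eigenspaces transitively. Take a unit parallel spinor $\phi$ fixed by both and put $\psi_0=r^{1/2}\phi$. The formula for a conformal change gives $\nabla_v\psi_0=-\frac{\sqrt U}{2r}v\cdot e_r\cdot\psi_0$, and $e_r\cdot\psi_0=-\tau_1\psi_0$.
\end{proof}

For $L=4\pi/n$ the soliton is
\[ \frac{d\sigma^2}{\sigma^2(1-\sigma^{-n})}+\sigma^2(1-\sigma^{-n})\,d\theta^2+\sigma^2g_X,\qquad\sigma\geq1 . \]
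It has $R=-n(n-1)$, and the substitution $\sigma=r(1+\frac14r^{-n})^{2/n}$ shows that $m=-1$. Replacing $(r,\gamma)$ by $(r/c,c^2\gamma)$ replaces $(L,m)$ by $(cL,c^{-n}m)$. This proves the last assertion of Theorem \ref{main}.

The soliton also supplies our potential. Put $b_\infty=\frac{n-1}2$ and $c_n=\frac{n-2}{n-1}$. Given $s>0$, define $b_*$ and $I$ on $[0,\infty)$ by
\[ t=\frac{2s}{n}\,\sigma\sqrt{1-\sigma^{-n}},\qquad b_*(t)=b_\infty\sqrt{1-\sigma^{-n}},\qquad I(t)=s+2\int_0^tb_* . \]

\begin{lem}\label{profile}
We have $0<b_*'(t)\leq Cs^{-1}(1+t/s)^{-n-1}$ and
\begin{gather}
b_*I-c_n\,t\,b_*^2=\tfrac14n(n-1)\,t,\label{ode}\\
0<I(t)-(n-1)t=(1+o(1))\,\frac t2\Big(\frac{2s}{nt}\Big)^n,\label{tail}
\end{gather}
where $o(1)\to0$ as $t/s\to\infty$.
\end{lem}

\begin{proof}
Differentiation in $\sigma$ shows that $I=\frac{2s}n\big((n-1)\sigma-\frac{n-2}2\sigma^{1-n}\big)$. The statements follow by substitution, using $1-\sqrt{1-\sigma^{-n}}\geq\frac12\sigma^{-n}$ for the positivity in \eqref{tail}.
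\end{proof}

\section{Proof of Theorem \ref{main}}

We scale so that $L=2\pi$. Suppose that the theorem fails, and choose $\mu_0$ with
\begin{equation}\label{contra}
(2/n)^n<(n-1)\mu_0<-m(g).
\end{equation}
We first bring the end to the form
\begin{equation}\label{model}
\frac{dr^2}{r^2+\mu(r)r^{2-n}}+r^2\gamma,\qquad\text{for which}\quad R+n(n-1)=-(n-1)r^{1-n}\mu' .
\end{equation}

\begin{lem}\label{normal}
There is a complete metric on $M$ with $R>-n(n-1)$ which, for large $r$, is \eqref{model} with $\mu=\mu_0+1/r$.
\end{lem}

\begin{proof}
Write $m=m(g)$. Since $\gamma$ is Ricci flat, the traceless Hessian $q$ of a function $f$ on $S^1\times X$ satisfies $\dv\dv q=c_n\Delta^2f$. So we can choose $f$ with $\dv\dv q=m-n\tr Q$. Let $\rho$ be large, let $t=\log(r/\rho)$, and let $\omega(t)$ be a cutoff equal to $1$ for $t\leq0$ and to $0$ for $t\geq1$. Define $a$ by $(n-1)a=-(1-\omega)m-\omega'\tr Q$. On $0\leq t\leq1$ take the metric
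\[ \frac{dr^2}{r^2(1+ar^{-n})}+r^2\big(\gamma+\omega r^{-n}Q+\omega'r^{2-n}q\big), \]
plus $\omega$ times the remainder in \eqref{asy}. The level sets of $r$ have $H=n-1+\frac12yr^{-n}+o(r^{-n})$, where $y=-n\omega\tr Q-(1-\omega)m$. Quadratic terms are $O(r^{4-2n})=o(r^{-n})$, as $n\geq5$. The Gauss and Riccati equations give
\[ R+n(n-1)=r^{-n}(\omega'\dv\dv q-\pt_ty)+o(\rho^{-n})=o(\rho^{-n}). \]

At $t=1$ we have reached \eqref{model} with $\mu=-m/(n-1)>\mu_0$. Continue with a function $\mu$ that has $\mu'<0$ for $t>1$, equals $\mu_0+1/r$ for large $r$, and satisfies $d\mu/dt\leq-c$ on $[2,3]$, with $c>0$ independent of $\rho$. Finally multiply the metric on $M$ by $1+\delta\rho^{-n}\omega(t-2)$. Where $t\leq2$, including the compact part, this raises the lower bound for $R$ by at least $\delta\rho^{-n}$. On $[2,3]$ it changes $R$ by $O(\delta\rho^{-n})$. Take $\delta$ small and then $\rho$ large.
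\end{proof}

From now on $g$ is this metric. The letters $C,c$ denote positive constants which depend only on $(M,g)$ unless stated otherwise. Near infinity
\[ g=u^{-2}\bar g,\qquad \bar g=dx^2+d\theta^2+g_X,\qquad u=1/r=u(x), \]
with $u(0)=0$ and $u'=\sqrt{1+\mu u^n}$. Fix $D_0\leq\frac12$ so that on the collar $0<x<D_0$
\[ u''\geq0,\qquad x\leq u\leq xu'\leq2x . \]
Bars refer to $\bar g$. A hypersurface with $\bar g$-unit normal $\bar\nu$ has
\begin{equation}\label{confH}
H=u\bar H-(n-1)u'\bar\nu(x).
\end{equation}
The {\em strip of depth} $D\leq D_0$ is the cover $(0,D)\times\mathbb R\times X$ of $\{x<D\}$. Put $h_D(x)=D-\sqrt{D^2-x^2}$.

\Def A {\em wall} of depth $D$ at $\theta_0$ is the boundary $\Sigma$ of an open subset $E$ of the strip which minimizes $g$-perimeter under compactly supported changes of $\bar g$-diameter less than $1$, and satisfies
\[ \{\theta<\theta_0-h_D(x)\}\subset E\subset\{\theta<\theta_0+h_D(x)\}. \]
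As usual, $E$ is normalized so that $\Sigma$ is the support of its perimeter measure.

\begin{lem}\label{wall}
There is $c_0>0$ such that, for $x\leq4c_0D$, every wall of depth $D$ is a smooth graph $\theta=\theta_0+w(x,y)$, $y\in X$, with $|\bn w|\leq1$ and $|\bn^jw|\leq C_jD^{1-n}x^{n-j}$.
\end{lem}

\begin{proof}
By \eqref{confH} and $u\leq xu'$, the domains $\{\pm(\theta-\theta_0)<t+D^{1-n}x^n\}$ have $H>0$. The function $h_D-D^{1-n}x^n$ vanishes at $x=0$ and $x=D$. So the maximum principle gives $|\theta-\theta_0|\leq D^{1-n}x^n$ on $\Sigma$. Now apply De Giorgi's theorem and the Schauder estimates in $\bar g$-balls of radius $x/2$.
\end{proof}

Since $\pt_\theta$ is a Killing field, the flux
\[ \Phi(\Sigma)=\int_X\frac{r^{n-1}\,\pt_xw}{\sqrt{1+|\bn w|^2}}\,d\!\vol_X \]
is independent of $x$.

For $k\geq1$ put $\beta_k=2^{1-k}\pi$ and $a_k=c_12^{-k}(k+9)^2$, where $c_1>0$ is so small that $a_1\leq\min(c_0/2,1/20)$. Then
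\begin{equation}\label{ak}
a_{k+1}\leq\frac{a_k}{1+a_k},\qquad a_kk^{-2}\leq\frac{\beta_k}8,\qquad a_k^2+\frac{\beta_k^2}{a_k^2}\leq Ck^{-4}.
\end{equation}

\Def A {\em $k$-wedge} of depth $D\leq D_0k^{-2}$ is a pair of walls $\Sigma_\pm=\pt E_\pm$ of depth $D$ at $\theta_\pm$, with $E_-\subset E_+$ and $\theta_+-\theta_-=\beta_k$, which has the following properties.
\begin{itemize}
\item[(W1)] For $p,q$ on different walls, $\overline{\dist}(p,q)-a_k(D-x(p))$ has a positive lower bound.
\item[(W2)] There are closed domains $P_i\subset M$ with smooth boundary, numbers $A_i\to(\pi-\beta_k)/2$ and $\ep_i\downarrow0$, and functions $\alpha_i:\pt P_i\to[-A_i,A_i]$ with
\[ \Lip\alpha_i<H+\ep_i . \]
The part of $P_i$ in $\{x<D\}$ lifts injectively to the strip. Its boundary there is a disjoint union $S_{i,-}\cup S_{i,+}$, and $\alpha_i=\pm A_i$ on $S_{i,\pm}$. In the strip, $P_i$ converges to the region between the walls and $S_{i,\pm}$ converges to $\Sigma_\pm$, locally in the Hausdorff sense. They coincide with their limits where $x\leq c_0D$.
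\end{itemize}

The model for (W2) is a plane sector of angle $\beta_k$ with rounded tip, $\alpha$ being the direction of the normal. A wedge remains a wedge if $D$ is decreased. The theorem now reduces to two statements.

\begin{prop}\label{exist}
For every $k$ there is a $k$-wedge of depth $D\geq ck^{-2}$ with $\Phi(\Sigma_+)\leq\Phi(\Sigma_-)$. For $x\leq cD$ its graphs satisfy
\begin{equation}\label{gap}
|\bn^j(w_+-w_-)|\leq C_jk^C\beta_k\,x^{n-\frac12-j}.
\end{equation}
\end{prop}

\begin{prop}\label{bound}
If such wedges exist for all $k$, then $(n-1)\mu_0\leq(2/n)^n$.
\end{prop}

The first is proved in Section 4, with the help of a smoothing lemma from Section 3. The second is proved in Sections 5 and 6, and it is the only place where spinors are used. Together they contradict \eqref{contra}. \qed

\section{Smoothing a capillary cut}

Let $P$ be a closed domain with smooth boundary $S$, possibly empty, and outer normal $N$. Let $\alpha:S\to[-A,A]$, $A<\pi/2$, satisfy $\Lip\alpha<H+\ep$. For $E\subset P$ consider
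\begin{equation}\label{cap}
\mathcal E(E)=\operatorname{Per}(E;\operatorname{int}P)+\int_S1_E\sin\alpha ,
\end{equation}
where $1_E$ is taken on $S$ in the sense of traces. Since $|\sin\alpha|\leq\sin A<1$, minimizers with data prescribed outside a compact set exist. A minimizer and its complement have positive lower volume density at all points of their supports, including points of $S$ \cite{DM}. We need no other boundary regularity.

\begin{lem}\label{smooth}
Suppose that $E$ minimizes $\mathcal E$ in a neighborhood of a compact set. Let $K$ be the support of $P\setminus E$, let $\Sigma$ be the closure of $\pt K\cap\operatorname{int}P$, and let $A<\alpha^*<\pi/2$. Then, over that compact set, there are a smooth domain $P'\subset P\setminus K$ and a function $\alpha':\pt P'\to[-A,\alpha^*]$ with $\Lip\alpha'<H+\ep$, such that
\begin{itemize}
\item[(i)] $(P',\alpha')=(P\setminus K,\alpha)$ outside any given neighborhood of $\Sigma$;
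\item[(ii)] $\alpha'=\alpha^*$ outside any given neighborhood of $S$;
\item[(iii)] along a given compact regular part of $\Sigma\setminus S$, the boundary of $P'$ is an arbitrarily close parallel hypersurface.
\end{itemize}
\end{lem}

\begin{proof}
Constants in this proof may depend on $P$.

{\em Step 1: touching.} Let $O=\{f<0\}$ be a smooth open set disjoint from $K$, let $y\in\pt O\cap K$, and let $\nu=\nabla f(y)$ be its outer unit normal. If $y\notin S$, the tangent cones of $\Sigma$ at $y$ lie in a half space, so $y$ is a regular point. If $y\in S$, we claim that
\begin{equation}\label{young}
\lp\nu,N\rp\leq\sin\alpha(y).
\end{equation}
Suppose not. The density bound excludes $\nu=N$. Let $h$ be the signed distance to $S$, negative in $P$, and put
\[ \tilde f=f+\dist(\cdot,y)^2-\delta h-\Lambda h^2,\qquad Z=\nabla\tilde f/|\nabla\tilde f| . \]
For $\delta$ small and then $\Lambda$ large we have, near $y$, that $\dv Z<0$, that $\lp Z,N\rp>\sin\alpha$ on $S$, and that $\tilde f\geq\dist(\cdot,y)^2$ on $K$. For small $t>0$ the set $\Omega=K\cap\{\tilde f<t\}$ is thus confined near $y$, and it has positive volume. The divergence theorem gives $\mathcal E(E\cup\Omega)-\mathcal E(E)\leq\int_\Omega\dv Z<0$, a contradiction.

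{\em Step 2: covering the cut by smooth sets.} Choose $\vartheta<1$ near $1$, and a smooth function $w$ on $S$ with $\sin\alpha<w<1$ close to $\sin\alpha$, so that for unit vectors $\nu$
\begin{equation}\label{angle}
\lp\nu,N\rp\leq w\quad\Longrightarrow\quad\alpha+\vartheta\angle(\nu,N)>\alpha^* .
\end{equation}
Extend $wN$ to a vector field of length less than $1$ supported near $S$. Let $\Psi$ be its flow for a small time $\rho$, and put $F=\dist(\cdot,\Psi(K))$. Then $K\subset\{F<\rho\}$.

Let $p\in P$ with $F(p)=\rho$. Let $\Psi(y)$ be a nearest point of $\Psi(K)$, lying in the direction $\nu$ from $p$. If $p$ or $y$ is on $S$, then
\[ h(y)=h(p)+\rho\,(\lp\nu,N\rp-w)+O(\rho^2). \]
If $y\in S$, this gives $\lp\nu,N\rp\geq w-O(\rho)$, contrary to \eqref{young} for $O=\Psi^{-1}(B_\rho(p))$. So $y$ is an interior regular point. If $p\in S$, it gives $\lp\nu,N\rp\leq w+O(\rho)$, so the conclusion of \eqref{angle} holds when $\rho$ is small.

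At $\Psi(y)$ the second fundamental form $\Pi$ of $\Psi(\Sigma)$ with respect to $\nu$ satisfies $|\tr\Pi|\leq C\rho(1+|\Pi|)$. Bend a small piece of this hypersurface into $\Psi(K)$, lowering $\Pi$ by $\rho$, so that $p$ is not focal. Along the geodesic to $p$, the Riccati equation keeps the largest principal curvature of the parallel hypersurfaces above $c|\Pi|-C\rho$. Hence at $p$
\[ H\geq-C\rho(1+|\Pi|)+\rho\,(c|\Pi|-C\rho)_+^2\geq-C'\rho>-\ep . \]
Let $F_p$ be the distance to the bent piece plus $\dist(\cdot,p)^4$. It is smooth near $p$, and $F_p\geq F$ with equality only at $p$. For small $t>0$, intersect $\{F_p<\rho+t\}$ with a small ball about $p$. The edge of this set lies in $\{F<\rho\}$, and we round it there. Along the regular part in (iii), $F$ is itself smooth and we use a single set of this kind.

By compactness, and adding one set with closure in $\{F<\rho\}$, we obtain finitely many smooth open sets $U_j$ covering $P\cap\{F\leq\rho\}$. On $\pt U_j\cap P\cap\{F\geq\rho\}$, the normal pointing into $U_j$ has $H>-\ep$, and at points of $S$ it satisfies the conclusion of \eqref{angle}.

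{\em Step 3: rounding.} Extend $\alpha$ and $N$ off $S$ by nearest point projection. We remove the $U_j$ from $P$ one at a time. Let $P_1$ be the current smooth domain, with normal $\nu_1$ and function $\alpha_1$. Near $\pt P_1\cap\{F\geq\rho\}$ we maintain $\Lip\alpha_1<H+\ep$, together with
\begin{itemize}
\item[$(*)$] wherever $\alpha_1<\alpha^*$, the point is within $\delta$ of $S$ and $\alpha_1\geq\alpha+\vartheta\angle(\nu_1,N)-\delta$.
\end{itemize}
Here $\delta$ starts at $0$ and will grow by arbitrarily small amounts.

Perturb the next set $U$ so that $\pt U$ is transverse to $\pt P_1$, and let $\nu_2$ point into $U$. By $(*)$, Step 2 and the triangle inequality,
\begin{equation}\label{corner}
\alpha_1+\vartheta\angle(\nu_1,\nu_2)>\alpha^*
\end{equation}
on the corner, near $\{F\geq\rho\}$. Let $f_1,f_2$ be the signed distance functions with gradients $\nu_1,\nu_2$. Let $\zeta(z)$ be smooth, equal to $\max(z,0)$ for $|z|\geq1$, with $\zeta''>0$ on $(-1,1)$. For small $t$ the new domain is $\{f_1+t\zeta((f_2-f_1)/t)\leq0\}$.

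Its normal $\nu$ is proportional to $(1-\lambda)\nu_1+\lambda\nu_2$, where $\lambda=\zeta'$. Regard $\omega=\angle(\nu_1,\nu)$ as a smooth function of the point and of $\lambda$, and put
\[ \alpha_{\rm new}=\min(\alpha^*,\alpha_1+\vartheta\omega) \]
on the rounded band. Off the band use $\alpha_1$ on $\pt P_1$ and $\alpha^*$ on $\pt U$. The tangential gradient of $\lambda$ points along $\pt_\lambda\nu$ and has length $q\geq c\zeta''/t$. Therefore
\[ H=H_\lambda+q\,\pt_\lambda\omega,\qquad\Lip\alpha_{\rm new}\leq\Lip\alpha_1+\vartheta q\,\pt_\lambda\omega+C\lambda, \]
where $\pt_\lambda\omega\geq c$. The function $H_\lambda$ is smooth and independent of $t$, and on the corner it reduces to the mean curvatures of the two faces at $\lambda=0,1$.

Let $t$ be small. For $\lambda$ near $0$, the inequality $\Lip\alpha_{\rm new}<H+\ep$ follows from the one for $\alpha_1$. For $\lambda$ near $1$, $\alpha_{\rm new}$ is constant by \eqref{corner}, and $H>-\ep$. In between, the term $(1-\vartheta)q\,\pt_\lambda\omega\geq c/t$ dominates. The triangle inequality preserves $(*)$. The last domain lies in $\{F>\rho\}$, and it is the required $P'$.
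\end{proof}

\section{Bisection}

The main point of the next lemma is that the new cut does not meet the old ones near infinity.

\begin{lem}\label{split}
Let $(\Sigma_-,\Sigma_+)$ be a $k$-wedge of depth $D$. If $k=1$, assume also that $S_{i,\pm}=\Sigma_\pm$ are graphs with $|\bn w|\leq1$ on the whole strip. Then there is a wall $\Sigma_0$ at $\theta_0=(\theta_-+\theta_+)/2$ such that $(\Sigma_-,\Sigma_0)$ and $(\Sigma_0,\Sigma_+)$ are $(k+1)$-wedges of any depth $D'\leq D_0(k+1)^{-2}$ satisfying
\[ \log(D/D')\geq Ck^{-4}(k+|\log D|). \]
\end{lem}

\begin{proof}
Write $a=a_k$ and $\beta=\beta_k$. Take $i$ large and drop it from the notation. Let $E\subset P$ minimize \eqref{cap} among sets equal to $P\cap\{\theta<\theta_0\}$ where $x<\ep$. Let $K=P\setminus E$.

{\em Step 1: a barrier.} Let $d$ be the $\bar g$-distance to $S_-$, and put
\[ \varphi=x+d/a,\qquad B_t=P\cap\{\varphi<t\},\qquad t\leq t_0=(1-\tfrac14k^{-4})D . \]
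By (W1), $B_t$ does not meet $S_+$. Since $aD\leq\beta/8$, the set $K\cap B_t$ lies in $\{x\geq\ep\}$. Each point of $B_t$ is joined to $S_-$ by a shortest $\bar g$-segment within $B_t$. Its foot is not on $\{x=0\}$, which the wall meets orthogonally.

Let $\bar\nu=\bn d$, and let $H$ be the mean curvature of the level sets of $d$ in this direction. Along a segment $\bar\nu(x)$ is constant. As $\bar g$ is Ricci flat and $u''\geq0$, differentiating \eqref{confH} gives
\[ H'\leq-\frac{\bar HH}{n-1},\qquad\text{hence}\qquad(uH)'\leq-\frac{H^2}{n-1}\leq0 . \]
At the foot $H\leq\ep$, and $H=0$ there if $x\leq c_0D$. Since $a\leq c_0/2$, we get $H\leq C\ep$ on $B_t$.

Let $Z=u(q\bar\nu+a\pt_x)$, with $q=1+O(a)$ chosen so that $|Z|_g=1$. Then $q$ is constant along segments, and so
\[ \dv Z=qH-(n-1)au'\leq-a . \]
Integration along the segments shows that this also holds in the sense of distributions. The angle between $Z$ and $\nabla\varphi$ is $O(a^2)$.

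Let $v(t)=\vol(K\cap B_t)$. The boundary of $K\cap B_t$ has three parts: one on $\{\varphi=t\}$, one on the cut, and one on $S_-$. Call their areas $\ell_1,\ell_2,\ell_3$. For almost every $t$, comparison with $E\cup B_t$ and the divergence theorem give
\begin{equation}\label{two}
\ell_2+\ell_3\sin A\leq\ell_1,\qquad(1-Ca^4)\ell_1+av\leq\ell_2+\ell_3 .
\end{equation}
(For the second inequality, test $\dv Z\leq-a$ against a cutoff in $\varphi$ times smooth approximations of $1_K$.) For $k\geq2$ the first inequality implies $\ell_2+\ell_3\leq C\ell_1$. For $k=1$ it gives $\ell_2\leq\ell_1$, and the divergence free unit field $u\pt_\theta$ gives $\ell_3\leq\sqrt2(\ell_1+\ell_2)$. Thus in all cases
\[ av\leq C(a^4+\beta^2)\ell_1 . \]
Let $W(t)=\int_{K\cap B_t}x$. Since $|\nabla\varphi|\leq4x/a$ and $x\leq\varphi$, the coarea formula gives $\ell_1\leq4W'/a$ and $W'\leq tv'$. By \eqref{ak} and the isoperimetric inequality for small volumes,
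\begin{equation}\label{vode}
v\leq Ck^{-4}W'\leq Ck^{-4}tv',\qquad\text{and}\qquad v^{\frac{n-1}n}\leq\frac{Ct}av'\ \text{ if }v\leq c .
\end{equation}

{\em Step 2: the barrier lies in $E$.} We first bound $v$ independently of $i$. For every $\delta>0$ we have $W\leq\delta v+C\delta^{2-n}$, so $W\leq Cv^{(n-2)/(n-1)}$. By \eqref{vode}, $V=\int_0^tv$ satisfies $V\leq C(V')^{(n-2)/(n-1)}$. Since $V$ is finite up to $t_0$, this forces $V(t)\leq C(t_0-t)^{2-n}$. As $v$ is monotone,
\[ v(t_1)\leq C(k^4/D)^{n-1},\qquad t_1=(1-\tfrac12k^{-4})D . \]
The first part of \eqref{vode} gives $v(t)\leq v(t_1)(t/t_1)^{ck^4}$ for $t\leq t_1$. So $v(t_2)\leq c(ak^{-4})^n$ for some $t_2$ with $\log(t_1/t_2)\leq Ck^{-4}(k+|\log D|)$. The second part gives $(v^{1/n})'\geq ca/t$ as long as $v>0$. Hence $v(t_3)=0$ for some $t_3$, independent of $i$, with
\[ \log(D/t_3)\leq Ck^{-4}(k+|\log D|). \]
Thus $E$ contains $B_{t_3}$. By symmetry, $K$ contains the corresponding set along $S_+$.

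{\em Step 3: the new wall.} Consider a half cylinder $\{x^2+(\theta-\theta_1)^2<t^2\}$ with $t<t_3$ and $\theta_1\leq\theta_0-t_3$. For large $i$ it misses $S_+$. Its intersection with $K$ misses $S_-$ by Step 2, and lies in $\{x\geq\ep\}$. Its radial unit field has negative divergence by \eqref{confH}. So adding this intersection to $E$ would lower $\mathcal E$, unless it is null. The same holds on the other side of $\theta_0$.

Let $i\to\infty$ along a subsequence, and let $E_0$ be the union of $E_-$ with the limit of $E$, in the strip of depth $t_3$. It satisfies the inclusions required of a wall at $\theta_0$. Its boundary $\Sigma_0$ is minimizing in the open region between $\Sigma_-$ and $\Sigma_+$, and
\begin{equation}\label{sep}
\overline{\dist}(p,\Sigma_\pm)\geq a(t_3-x(p)),\qquad p\in\Sigma_0 .
\end{equation}

Let $F$ be any competitor for $E_0$. Replacing $F$ by $(F\cup E_-)\cap E_+$ does not increase perimeter, since $E_\pm$ are minimizing. Now let $d$ and $B_{t_3}$ be defined from $\Sigma_-$. Nearest points on $\Sigma_-$ are regular, so Step 1 gives $\dv(u\bar\nu)\leq0$. Hence adding $B_{t_3}\cap\{d<\delta\}$ to $F$, for almost every small $\delta$, does not increase perimeter either. Treat $\Sigma_+$ likewise. The resulting set differs from $E_0$ in a compact subset of the open region. So $\Sigma_0$ is a wall.

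{\em Step 4: the two halves are wedges.} Let $D'<t_3$. By \eqref{sep}, for $p\in\Sigma_0$ and $q\in\Sigma_\pm$ we also have $\overline{\dist}(p,q)\geq\frac a{1+a}(t_3-x(q))$. With \eqref{ak} this gives (W1).

For (W2), apply Lemma \ref{smooth} to $E\subset P_i$ outside $\{x<c_0D'/2\}$, with $\alpha_i^*\to\pi/2$ and with shrinking neighborhoods. Over $c_0D'\leq x\leq2c_0D'$ the new face converges smoothly to $\Sigma_0$, by Lemma \ref{wall}, De Giorgi's theorem and (iii). A cutoff joins it there to $\Sigma_0$, with an error in $H$ that tends to $0$. For $x\leq c_0D'$ we take the region between $\Sigma_-$ and $\Sigma_0$. Finally subtract from $\alpha'$ the midpoint of $[-A_i,\alpha_i^*]$. Half the length of this interval tends to $(\pi-\beta/2)/2$, as required. The other half is treated by exchanging $E$ with $K$ and $\alpha$ with $-\alpha$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exist}]
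Minimize perimeter in $M$ among sets equal to $\{0<\theta<\pi\}$ where $x<\ep$, and let $\ep\to0$. The half cylinders of Step 3 show that the limit defines walls of depth $D_0$ at $0$ and $\pi$. Smooth the limit set and its complement by Lemma \ref{smooth}, with $S=\emptyset$, and join them to the walls over $c_0D_0\leq x\leq2c_0D_0$. With $\alpha=0$ we obtain two $1$-wedges of depth $D_1=c_0D_0$, to which Lemma \ref{split} applies.

Their values of $\Phi(\Sigma_+)-\Phi(\Sigma_-)$ are opposite, and this difference is additive under bisection. So at each stage we can keep a wedge for which it is nonpositive. Write the depths as $D_1k^{-2}e^{-z_k}$, $z_k\geq0$. Lemma \ref{split} allows $z_{k+1}=z_k+Ck^{-4}(k+z_k)$, and then $z_k$ is bounded.

It remains to prove \eqref{gap}. The function $G=1+(w_+-w_-)/\beta_k$ is positive and tends to $1$ as $x\to0$. Subtracting the two minimal surface equations gives
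\[ \overline{\dv}(r^{n-1}\mathfrak a\,\bn G)=0,\qquad|\mathfrak a-\mathrm{Id}|+x|\bn\mathfrak a|\leq C(x/D)^{2n-2}. \]
The Harnack and Schauder estimates give $|\bn G|\leq CG/x$. The flux inequality therefore implies
\[ \frac d{dx}\int_XG\leq\frac Cx\Big(\frac xD\Big)^{2n-2}\int_XG, \]
so $\int_XG\leq C$. By Harnack's inequality in balls of radius $x/2$, we get $G\leq Cx^{2-n}$. For $x\leq cD$ the function $x^{n-1/2}$ is a supersolution. Comparing at $x=cD$ and as $x\to0$, we find $|G-1|\leq Ck^Cx^{n-1/2}$. The Schauder estimates give the derivatives.
\end{proof}

\section{The Dirac operator on a thin wedge}

Take a wedge from Proposition \ref{exist} with $k$ large, and put
\[ \beta=\beta_k,\qquad T=\beta^{-1/(4n)},\qquad\delta=\beta^{1/2}=T^{-2n},\qquad\kappa=T^{\frac32-n}. \]
Any power of $k$ is small compared with any positive power of $T$. Choose $(P,\alpha)$ from (W2) with $\ep\leq\beta^2$ and $s:=\cos A=\beta/2+O(\beta^2)$. By approximation we may take $\alpha$ smooth. The region $r\leq T$ is understood to include the compact part of $M$.

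We make the end standard in two stages. On $T\leq r\leq2T$ we multiply $\mu$ and $w_\pm$ by a cutoff in $r/T$ which decreases from $1$ to $0$. Beyond $2T$, the domain $P$ is then the slab $\theta_-\leq\theta\leq\theta_+$ in the metric $r^{-2}dr^2+r^2\gamma$. Next let $\chi$ be a cutoff in $r/T$ which decreases from $1$ to $0$ on $2T\leq r\leq4T$. On the two walls, for $r\geq2T$, redefine $\alpha=\pm\arccos(\chi s)$. Thus $\cos\alpha\geq\chi s$ everywhere.

With $N$ the outer normal, our boundary condition is
\begin{equation}\label{bc}
\Gamma\psi=\psi,\qquad\Gamma=N\cdot(-\cos\alpha\,\tau_1+\sin\alpha\,\tau_2).
\end{equation}
The spinor $\psi_0$ of Lemma \ref{killing} is defined on $P\cap\{r\geq T\}$, and it satisfies \eqref{bc} for $r\geq4T$.

Now let $d$ be the $g$-distance to $\pt P$, and let $\nu=\nabla d$. Up to a null set, $P$ is the disjoint union of the normal segments from $\pt P$ to the cut locus. On a segment let $j(t)$ be the Jacobian of the normal exponential map, and let $\ell$ be the smaller of $1$ and the length. Since $H\geq-1$ and the curvature is bounded independently of $k$,
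\begin{equation}\label{jac}
(\log j)'\leq C .
\end{equation}
With $b_*$ from Lemma \ref{profile}, put $b_1(t)=b_*(\min(t,1))$. On each segment put
\[ \eta_1(t)=\frac1{j(t)}\int_t^\ell b_1'\,j\quad(t<\ell),\qquad\eta_1(t)=0\quad(t\geq\ell). \]
Define on $P$
\[ b=b_\infty+\chi\,(b_1(d)-b_\infty),\qquad\eta=\chi\eta_1,\qquad B=b+\eta,\qquad\lambda=\frac B{n-1}. \]
These functions are measurable and bounded independently of $k$, and $b$ is Lipschitz. With $\Di$ the Dirac operator, we use
\[ \hn_v=\nabla_v-\lambda\,v\cdot\tau_1+\eta\lp v,\nu\rp\,\nu\cdot\tau_1,\qquad\hD=\sum e_i\cdot\hn_{e_i}=\Di+(n\lambda-\eta)\tau_1 . \]
For $r\geq4T$ we have $\hn\psi_0=0$. Write $J(v)=\lp v\cdot\tau_1\psi,\psi\rp$.

\begin{lem}\label{master}
Let $z\in\{0,1\}$. Let $\psi\in H^1_{\rm loc}(P)$ satisfy \eqref{bc}, with $\psi-z\psi_0\in H^1$ on $\{r\geq T\}$. For large $k$,
\begin{multline*}
\int_P|\hD\psi|^2\geq(1-C\delta)\int_P|\hn\psi|^2+cT^{-n-1}\int_{r\leq T}|\psi|^2\\
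-C\delta\int_{T\leq r\leq8T}|\psi|^2+\mathcal A_1+\mathcal A_2+\mathcal A_3,
\end{multline*}
where
\begin{gather*}
\mathcal A_1=\frac14\int_{T\leq r\leq2T}(R+n(n-1))|\psi|^2,\qquad
\mathcal A_2=\frac12\int_{\pt P\cap\{T\leq r\leq2T\}}H|\psi|^2,\\
\mathcal A_3=\int_P(b_1-b_\infty)J(\nabla\chi)-\frac12\int_{\pt P\cap\{r\geq2T\}}|\nabla\alpha||\psi|^2 .
\end{gather*}
\end{lem}

\begin{proof}
By density we may assume that $\psi$ is smooth and equal to $z\psi_0$ for large $r$.

{\em Step 1: the integral inequality.} Let $\tau'=\sin\alpha\,\tau_1+\cos\alpha\,\tau_2$. Since $N\cdot\tau'$ anticommutes with $\Gamma$,
\begin{equation}\label{Jnu}
J(\nu)=\cos\alpha\,|\psi|^2\quad\text{on }\pt P .
\end{equation}
The boundary term in the Lichnerowicz formula is $\sum\lp N\cdot e_a\cdot\nabla_{e_a}\psi,\psi\rp$, where the $e_a$ are tangent to $\pt P$. Each $N\cdot e_a$ anticommutes with $\Gamma$. Differentiating \eqref{bc}, we see that this term equals
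\[ \tfrac12\sum\lp N\cdot e_a\cdot(\nabla_{e_a}\Gamma)\psi,\psi\rp=-\tfrac12H|\psi|^2+\tfrac12\lp\nabla\alpha\cdot\tau'\psi,\psi\rp\leq-\tfrac12(H-|\nabla\alpha|)|\psi|^2 . \]
Expanding the squares and using $\dv J=2\lp\tau_1\Di\psi,\psi\rp$, we find
\[ |\nabla\psi|^2-|\Di\psi|^2=|\hn\psi|^2-|\hD\psi|^2-b\dv J-\eta\,\pt_\nu(J(\nu))+(2Bb-c_nB^2)|\psi|^2 . \]
Integrate $b\dv J$ by parts on $P$. Integrate the next term by parts on each segment, using $(\eta_1j)'=-b_1'j$. The two terms containing $b_1'$ cancel. At infinity the Lichnerowicz term is $-b_\infty J(e_r)$, and it cancels the term coming from $bJ$. With $Z=2Bb-c_nB^2-\frac14n(n-1)$ we obtain
\begin{align}
\int_P|\hD\psi|^2\geq{}&\int_P|\hn\psi|^2+\frac14\int_P(R+n(n-1))|\psi|^2+\frac12\int_{\pt P}(H-|\nabla\alpha|)|\psi|^2\notag\\
&+\int_P\big((b_1-b_\infty)J(\nabla\chi)+\eta_1(\pt_\nu\chi)J(\nu)\big)\label{id}\\
&+\int_PZ|\psi|^2+\int_{\pt P}\chi sB|\psi|^2 .\notag
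\end{align}

{\em Step 2: one segment.} We claim that on every segment
\begin{equation}\label{seg}
\int_0^\ell(Z+C\delta)\,j\,dt+\chi(0)\,s\,B(0)\geq0 .
\end{equation}
First suppose that $\chi$ is constant and $j$ is nonincreasing. Then $j(t)=\mathfrak m((t,\ell])$ for a probability measure $\mathfrak m$ on $(0,\ell]$, and $B(t)$ is the $\mathfrak m$-average of $b$ over $(t,\ell]$. Since $Z$ is concave in $B$, Jensen's inequality and Fubini's theorem give
\[ \int_0^\ell Zj\,dt+\chi sB(0)\geq\int Y_\chi(l)\,d\mathfrak m(l), \]
where
\[ Y_\chi(l)=b(l)\Big(\chi s+2\int_0^lb\Big)-c_n\,l\,b(l)^2-\tfrac14n(n-1)\,l . \]
This is a quadratic polynomial in $\chi$. It vanishes at $\chi=0$, and by \eqref{ode} also at $\chi=1$. Its leading coefficient is
\[ (b_*-b_\infty)\big(I-(n-1)l\big)-c_n\,l\,(b_*-b_\infty)^2, \]
which is negative by \eqref{tail}. So $Y_\chi\geq0$ for $0\leq\chi\leq1$.

In general, replace $j$ by $e^{-Ct}j$, which is nonincreasing by \eqref{jac}, and freeze $\chi$ at the foot. Lemma \ref{profile} gives
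\[ tb_1'\leq C,\qquad\int_0^1tb_1'\,dt\leq C\beta,\qquad|Z|\leq C(b_\infty-b_1)\leq C(1+t/\beta)^{-n}\quad(t\leq1). \]
So the first replacement changes $B(t)$ by $O(\beta)$, changes $Zj$ by $O(\beta)j$, and changes $sB(0)$ by $O(\beta)\int_0^\ell j$. A segment on which $\chi$ varies has length $O(\beta T)$, so the second changes $Z$ by $O(\delta)$. This proves \eqref{seg}.

{\em Step 3: the errors.} The bound on $Z$ and \eqref{jac} give $|\int_t^\ell(Z+C\delta)j|\leq C\delta j(t)$. Multiply \eqref{seg} by $|\psi(0)|^2$ and integrate by parts. This yields
\[ \int_0^\ell Z|\psi|^2j\,dt+\chi sB|\psi|^2(0)\geq-C\delta\int_0^\ell\big(|\psi|^2+\big|\pt_t|\psi|^2\big|\big)j\,dt . \]
Where $d\geq1$ we have $Z=O(\beta^n)$, and segments with $\chi\equiv0$ contribute nothing. Also $|\nabla\psi|\leq|\hn\psi|+C|\psi|$. So the last line of \eqref{id} is at least
\begin{equation}\label{err}
-C\delta\int_{r\leq8T}\big(|\psi|^2+|\hn\psi|^2\big).
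\end{equation}
The term containing $\pt_\nu\chi=O(\beta T)$ has the same lower bound.

For $r\leq T$ we have $H-|\nabla\alpha|\geq-\beta^2$. By \eqref{Jnu} and the divergence theorem for $J$ times a cutoff,
\[ s\int_{\pt P\cap\{r\leq T\}}|\psi|^2\leq C\int_{r\leq2T}\big(|\psi|^2+|\hn\psi|^2\big). \]
So this part of the boundary integral is also bounded below by \eqref{err}. Finally $R+n(n-1)\geq cT^{-n-1}\gg\delta$ for $r\leq T$, which absorbs the $|\psi|^2$ errors there.
\end{proof}

\section{Recovering the mass}

We now prove Proposition \ref{bound}. Let $\psi$ be as in Lemma \ref{master}, and put $\xi=\psi-z\psi_0$ on $\{r\geq T\}$. Let $\Omega=P\cap\{T\leq r\leq8T\}$. Then
\[ \int_\Omega|\psi_0|^2\leq C\beta T^n . \]
By Lemma \ref{wall}, the walls in $\Omega$ are $O(\kappa)$-close in $C^2$ to $\{\theta=\theta_\pm\}$, with respect to $g$. By \eqref{gap}, they are $O(\kappa\beta T)$-close in $C^2$ to being translates of each other. Hence in $\Omega$ the segments have length $(1+o(1))\beta r/2$ and $j=1+O(\delta)$. It follows that $\nu=\pm e_\theta+O(\kappa)$ and $\lambda=\frac12+O(\kappa)$.

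\begin{lem}\label{hardy}
We have $\displaystyle\int_{r\geq T}|\xi|^2\leq C\int_P|\hn\psi|^2+Cz\kappa^2\beta T^n$.
\end{lem}

\begin{proof}
For $r\geq4T$ we have $|e_r|\xi||\leq|\hn\psi|+\frac12|\xi|$. Hardy's inequality on radial lines gives $\frac{n-1}2\|\xi\|\leq\|e_r|\xi|\|$ in $L^2(\{r\geq4T\})$. This proves the estimate there.

In $\Omega$ follow the curves on which $y\in X$ and the relative position between the walls are fixed. They have bounded length, and their unit tangents $v$ satisfy $\lp v,\nu\rp=O(\kappa)$. By Lemma \ref{killing}, $|\hn_v\psi_0|\leq C\kappa|\psi_0|$. So
\[ |\nabla_v\xi|\leq|\hn\psi|+C|\xi|+Cz\kappa|\psi_0| . \]
Integrate this inward from $\{4T\leq r\leq8T\}$.
\end{proof}

Call a quantity {\em negligible} if it is bounded by $o(1)\int_P|\hn\psi|^2+z\,o(\beta)$ as $k\to\infty$, uniformly in $\psi$. Write $\approx$ for equality up to negligible terms. Since $\kappa^2\beta T^n=\beta T^{3-n}$, Lemma \ref{hardy} and the Cauchy--Schwarz inequality show that
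\[ T^{-1}\int_\Omega|\xi|^2\qquad\text{and}\qquad\kappa\int_\Omega(|\psi|+|\xi|)\big(|\xi|+|\hn\psi|+\kappa|\psi|\big) \]
are negligible. In particular $\delta\int_\Omega|\psi|^2\approx0$, and
\begin{equation}\label{freeze}
\int_\Omega e\,|\psi|^2\approx z\int_\Omega e\,r\qquad\text{for any function }e=O(\kappa).
\end{equation}

\begin{lem}\label{three}
Up to negligible terms,
\[ \mathcal A_1+\mathcal A_2+\mathcal A_3\geq\tfrac14z\beta\vol(X)\big((n-1)\mu_0-(2/n)^n\big). \]
\end{lem}

\begin{proof}
{\em The first term.} On $[T,2T]$ the function $\mu$ falls from $\mu_0+1/T$ to $0$. The volume element is $(1+o(1))r^{n-2}\,dr\,d\theta\,d\!\vol_X$. By \eqref{model} and \eqref{freeze},
\[ \mathcal A_1\approx\tfrac14z\beta\vol(X)(n-1)\mu_0 . \]

{\em The second term.} All integrals here are over $T\leq r\leq2T$. Define $e(r,y)$ by requiring $\int_PeF=\frac12\int_{\pt P}HF$ for every function $F$ independent of $\theta$. On each wall $H=O(\kappa)$. The contributions of the two walls cancel up to $O(\kappa\beta T)$, and the width is comparable to $\beta T$. So $e=O(\kappa)$. Integrating across the width gives
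\[ \Big|\mathcal A_2-\int_Pe|\psi|^2\Big|\leq C\kappa\int_P\big|e_\theta|\psi|^2\big| . \]
Since $e_\theta\cdot\tau_1$ anticommutes with $e_r\cdot\tau_1$, we have $\lp e_\theta\cdot\tau_1\psi_0,\psi_0\rp=0$. From the definition of $\hn$,
\[ \big|e_\theta|\psi|^2\big|\leq2|\psi||\hn\psi|+C|J(e_\theta)|+C\kappa|\psi|^2,\qquad|J(e_\theta)|\leq C(|\psi|+|\xi|)|\xi| . \]
Hence $\mathcal A_2\approx\frac z2\int_{\pt P}Hr$.

Apply the first variation formula to the Killing field $\pt_\theta$ on each modified wall. Its flux is $\Phi(\Sigma_\pm)$ at $r=T$ and zero at $r=2T$, so $\int H\lp\pt_\theta,N\rp=-\Phi(\Sigma_\pm)$. Moreover $\lp\pt_\theta,N\rp=\pm r(1+O(\kappa^2))$, and the errors from the two walls again cancel up to a factor $O(\beta T)$. Therefore
\[ \int_{\pt P}Hr=\Phi(\Sigma_-)-\Phi(\Sigma_+)+O(\kappa^2\beta T^n)\geq-o(\beta). \]

{\em The third term.} Here $P$ is an exact slab, whose $\theta$-intervals have length $\beta r$. Replacing $|\psi|^2$ and $J(e_r)$ by their averages over these intervals produces an error of the size \eqref{err}. Put $\varpi=I(\beta r/2)-(n-1)\beta r/2$. The average of $b_\infty-b_1(d)$ is $(s-\varpi)/(\beta r)+O(\delta)$. Also $\nabla\chi=-|\nabla\chi|e_r$ and $|\nabla\alpha|=(1+O(\beta^2))s|\nabla\chi|$. Thus
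\[ \mathcal A_3\approx\int_P\frac{|\nabla\chi|}{\beta r}\big((s-\varpi)J(e_r)-s|\psi|^2\big). \]
Since $e_r\cdot\tau_1\psi_0=\psi_0$, we have $0\leq|\psi|^2-J(e_r)\leq2|\xi|^2$. As $s/(\beta r)=O(T^{-1})$, we may replace $J(e_r)$ by $|\psi|^2$. By \eqref{tail},
\[ \frac{\varpi}{\beta r}=\frac{1+o(1)}4\Big(\frac2{nr}\Big)^n . \]
Now \eqref{freeze} gives $\mathcal A_3\approx-\frac14z\beta\vol(X)(2/n)^n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bound}]
By Lemmas \ref{master} and \ref{three}, for large $k$,
\begin{multline}\label{final}
\int_P|\hD\psi|^2\geq\frac12\int_P|\hn\psi|^2+cT^{-n-1}\int_{r\leq T}|\psi|^2\\
+\frac z4\,\beta\vol(X)\big((n-1)\mu_0-(2/n)^n-o(1)\big).
\end{multline}
Take $z=0$. Together with Lemma \ref{hardy}, this gives $\|\psi\|_{H^1}\leq C_k\|\hD\psi\|_{L^2}$ on the space $H^1_\Gamma$ of $H^1$ spinors satisfying \eqref{bc}. So $\hD:H^1_\Gamma\to L^2$ has closed range.

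Let $\phi\in L^2$ be orthogonal to the range. Then $\Di\phi=(n\lambda-\eta)\tau_1\phi\in L^2$. The involution $\Gamma$ anticommutes with the symbol of the boundary Dirac operator, so it defines an elliptic local boundary condition. By boundary regularity for such conditions \cite{BB}, $\phi$ is locally $H^1$ up to the boundary and satisfies the adjoint condition $\Gamma\phi=-\phi$. Hence $\tau_1\tau_2\phi$ satisfies \eqref{bc} and is annihilated by $\hD$. Multiply it by cutoffs which exhaust $P$ and whose gradients tend to $0$ uniformly. The estimate above then shows that $\phi=0$. So $\hD$ is onto.

Let $\tilde\psi_0$ be $\psi_0$ times a cutoff which vanishes for $r\leq4T$ and equals $1$ for $r\geq8T$. It satisfies \eqref{bc}, and $\hD\tilde\psi_0$ has compact support. We can therefore find $\psi\in\tilde\psi_0+H^1_\Gamma$ with $\hD\psi=0$. Apply \eqref{final} with $z=1$, divide by $\beta$ and let $k\to\infty$. This gives $(n-1)\mu_0\leq(2/n)^n$.
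\end{proof}

\section{The spin structure on $X$}

It is not enough in Theorem \ref{main} that $M$ be spin and that $X$ have a parallel spinor for some spin structure. Let $Y$ be a Ricci flat K3 surface, and let $X$ be the product of $Y$ with a circle of length $L'<L$. Let $M=\mathbb R^2\times S^1\times Y$ be the soliton in which the shorter circle bounds the disk. It is a spin manifold of dimension $7$ with $R=-n(n-1)$, and it satisfies \eqref{asy}. Its mass is
\[ m(g)=-\Big(\frac{4\pi}{nL'}\Big)^n<-\Big(\frac{4\pi}{nL}\Big)^n . \]
The spin structure that $M$ induces on $X$ is antiperiodic along the shorter circle, so it has no parallel spinor. If the induced structure is periodic instead, Theorem \ref{main} gives the bound $-(4\pi/nL)^n$, however small $L'$ may be.

\end{document}
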